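\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{applemma}{Lemma}
\renewcommand{\theapplemma}{A.\arabic{applemma}}

\newcommand{\HH}{{\mathbb H}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\G}{\Gamma}
\newcommand{\Seg}{{\mathcal S}}
\newcommand{\Ring}{{\mathcal R}}
\newcommand{\Ball}{{\mathbf B}}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Wild ends and limits of surface groups in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that there is a complete hyperbolic $4$-manifold, homotopy equivalent to a closed surface and with injectivity radius bounded below, which is not the interior of any compact manifold. The same construction gives a sequence of Kleinian surface groups in dimension four, with a uniform lower bound on injectivity radius, which converges algebraically but not strongly. Thus the conjectures of Marden and of J{\o}rgensen both fail for surface groups in $\HH^4$.
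\end{abstract}

\maketitle

\section{Introduction}

Ends and limits of hyperbolic $3$-manifolds with finitely generated fundamental group are by now well understood. Marden~\cite{marden} conjectured that every such manifold is \emph{tame}, that is, homeomorphic to the interior of a compact manifold. Bonahon~\cite{bonahon} proved this for freely indecomposable groups, and Agol~\cite{agol} and Calegari--Gabai~\cite{CG} proved it in general. J{\o}rgensen conjectured that an algebraic limit with no new parabolics is a strong limit. This is also known, by work of Thurston~\cite{thurston}, Anderson--Canary~\cite{AC} and others, combined with tameness and the covering theorem~\cite{canary}. The basic case of both results is the following.

\begin{theorem}[\cite{thurston, bonahon, AC}]\label{dim3}
Let $S$ be a closed orientable surface of genus at least two, and let $\rho\colon\pi_1(S)\to\Isom^+(\HH^3)$ be discrete, faithful and without parabolics. Then $\HH^3/\rho(\pi_1(S))$ is tame, and every sequence of discrete faithful representations which converges algebraically to $\rho$ converges strongly.
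\end{theorem}

In dimension four, a finitely generated Kleinian group need not be finitely presented, by examples of Kapovich--Potyagailo~\cite{KP} and Bowditch--Mess~\cite{BM}. The quotient manifold then fails to be tame for purely algebraic reasons. Kapovich~\cite[Section~4]{kap-survey} suggests that in higher dimensions one should look for structure theorems among groups of finite type. The meaningful form of Marden's question is accordingly whether a complete hyperbolic manifold with the homotopy type of a finite complex must be tame. To our knowledge this has been open in every dimension above three, as has the analogue of J{\o}rgensen's conjecture. We show that neither half of Theorem~\ref{dim3} survives in $\HH^4$.

\begin{introthm}\label{thm:wild}
There are a closed orientable surface $S$ and a discrete faithful representation $\rho\colon\pi_1(S)\to\Isom^+(\HH^4)$ such that $\HH^4/\rho(\pi_1(S))$ has injectivity radius bounded away from zero and is not homeomorphic to the interior of any compact topological manifold.
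\end{introthm}

\begin{introthm}\label{thm:limit}
There are a closed orientable surface $S$ and discrete faithful representations $\rho_n\colon\pi_1(S)\to\Isom^+(\HH^4)$, $n=1,2,\ldots,\infty$, such that:
\begin{enumerate}
\item the injectivity radii of all the manifolds $\HH^4/\rho_n(\pi_1(S))$, $n\le\infty$, have a common positive lower bound;
\item $\rho_n$ converges algebraically to $\rho_\infty$;
\item no subsequence converges strongly, and the limit set of $\rho_n$ does not converge to that of $\rho_\infty$ in the Hausdorff metric.
\end{enumerate}
\end{introthm}

By (1), neither the algebraic limit nor any geometric limit contains a parabolic. Theorem~\ref{thm:limit} passes to all higher dimensions by inclusion. We make no claim about tameness in dimensions above four, or for free groups.

The proof of Theorem~\ref{thm:limit} uses a phenomenon studied in the work of Mj and Series~\cite{MS} on limits of limit sets. When a loxodromic $\rho_n(\tau)$ degenerates to a parabolic, high powers $\rho_n(\tau^{m_n})$ may remain bounded, as in the examples of J{\o}rgensen (see~\cite{JM}) and Kerckhoff--Thurston~\cite{KT}. Mj and Series control the limit sets in this situation by treating the long word $\tau^{m_n}$ as an additional generator. A long word also appears in our construction: \emph{we prescribe the image of the long word, together with the path which its prefixes are to follow, and then solve for the short generators.}

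Here is how this works. We make a cocompact lattice $\G$ of $\HH^3$ act on $\HH^4$ so that one element $\tau$ becomes a translation of $\RR^3$, and the limit set lies in a tube about a line. By Theorem~\ref{flex}, arbitrarily small changes in the generators steer this tube in any direction. For Theorem~\ref{thm:wild} we send $\tau^N$ to a dilation and lead the tube along a knot. We then pass to a fibre subgroup which contains a power of $\tau$, so that the knot is repeated infinitely often in the end of the manifold. For Theorem~\ref{thm:limit} we lead the tube along a spiral, so that the image of $\tau^n$ tends to a second translation. This time we take a fibre subgroup which contains no conjugate of a non-trivial power of $\tau$. It has no parabolics, but its geometric limit is still enlarged by the second translation.

Several ingredients are due to others. The idea of knotting a periodic chain of balls to obtain a wild limit sphere belongs to Apanasov and Tetenov~\cite{AT}; see also Gromov--Lawson--Thurston~\cite{GLT} for knotted limit circles. Those groups are geometrically finite, so their quotients are tame. Passing to a fibre subgroup in order to repeat a feature infinitely often goes back to~\cite{KP, kap-cusps}, and in~\cite{kap-cusps} it produces infinitely many cusps. The fibration we use is Thurston's. For another recent failure of the three-dimensional theory of surface groups, see Dular~\cite{dular}, who finds an action on a higher-dimensional hyperbolic space with no Cannon--Thurston map.

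Section~\ref{sec:prelim} collects the results we quote, and Section~\ref{sec:group} describes the lattice and its two fibre subgroups. In Section~\ref{sec:rods} we build the tube and prove that it can be steered. Section~\ref{sec:criterion} contains a criterion, Theorem~\ref{criterion}, for a cyclic cover not to be tame. Theorems~\ref{thm:wild} and~\ref{thm:limit} are proved in Sections~\ref{sec:knot} and~\ref{sec:limits} respectively. Some Euclidean computations are postponed to the Appendix.

\section{Preliminaries}\label{sec:prelim}

\subsection{Kleinian groups}
We use the upper half space model of $\HH^4$, with boundary $\RR^3\cup\infty$, and identify M\"obius maps of the boundary with isometries. A \emph{Kleinian group} is a discrete subgroup $G$ of $\Isom(\HH^4)$. Its regular set is denoted $\Omega$. The group is \emph{convex cocompact} if $(\HH^4\cup\Omega)/G$ is compact. If it is also torsion free, then this quotient is a smooth manifold with boundary, and the injectivity radius of $\HH^4/G$ is bounded away from zero; see~\cite{kap-survey}.

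Representations $\rho_n$ of a group $K$ converge \emph{algebraically} to $\rho_\infty$ if they converge on each element. They converge \emph{strongly} if in addition $\rho_n(K)\to\rho_\infty(K)$ as closed subsets of $\Isom(\HH^4)$. In that case every limit of a sequence $\rho_n(k_n)$, $k_n\in K$, belongs to $\rho_\infty(K)$.

\subsection{Reflection groups}\label{sec:poincare}
We need the following case of Poincar\'e's theorem; see~\cite[Chapter~5]{VS}. Let $\Pi$ be a convex polyhedron in hyperbolic space, bounded by a locally finite family of hyperplanes, its \emph{walls}, any two of which are disjoint or orthogonal. Then the reflections in the walls generate a discrete group whose translates of $\Pi$ tile the space, and which acts simply transitively on the tiles. Defining relations are that the generators are involutions and that reflections in orthogonal walls commute.

\subsection{Three-manifolds}\label{sec:3mfd}
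Write $\|Z\|$ for the simplicial volume of a closed oriented $3$-manifold $Z$, and $v_3$ for the volume of a regular ideal tetrahedron. We call a compact $3$-manifold \emph{hyperbolic} if its interior has a complete hyperbolic metric of finite volume. We use four standard facts.
\begin{enumerate}
\item[(F1)] If $\Sigma\to Z$ takes the fundamental class of a closed oriented $3$-manifold $\Sigma$, not necessarily connected, to $\pm[Z]$, then $\|\Sigma\|\ge\|Z\|$; see~\cite{gromov}.
\item[(F2)] If $Z$ is cut along disjoint incompressible tori and $X_1,\ldots,X_m$ are hyperbolic pieces, then $\|Z\|\ge\sum\vol(X_i)/v_3$; see~\cite{gromov, soma}.
\item[(F3)] A $\pi_1$-injective embedded torus in the interior of $T^2\times[0,1]$ is parallel to the boundary~\cite[Section~3]{waldhausen}.
\item[(F4)] Every loop in a closed orientable $3$-manifold is homotopic to a knot with hyperbolic exterior. This is~\cite[Theorem~1.1]{myers} together with Thurston's hyperbolisation theorem.
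\end{enumerate}

\subsection{Notation}
Points of $\RR^3$ are written $z=(z_1,z_2,z_3)$, and $z_3$ is called the \emph{height}. The closed Euclidean ball of radius $\varrho$ about the origin is $\Ball(\varrho)$, and hyperbolic distance is $d_\HH$. Throughout, $t=\sqrt{22}$ and $\ell=4t$.

\section{The dodecahedral group}\label{sec:group}

Let $\Delta\subset\HH^3$ be the regular right angled dodecahedron and $W$ its reflection group. We use the same letter for a face and for the reflection in it. Choose an edge $a\cap b$, and let $s,r$ be the faces at its two ends. The other eight faces can be named so that the neighbours of each face, in cyclic order, are as follows:
\begin{equation}\label{adj}
\begin{array}{lll}
a\colon b,s,c,c',r \quad& b\colon a,s,d,d',r \quad& s\colon a,b,d,e,c\\
r\colon a,b,d',e',c' & c\colon a,s,e,x,c' & d\colon b,s,e,y,d'\\
e\colon s,c,x,y,d & c'\colon a,r,e',x,c & d'\colon b,r,e',y,d\\
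e'\colon r,c',x,y,d' & x\colon c,e,y,e',c' & y\colon d,e,x,e',d'.
\end{array}
\end{equation}

The group $E=\langle a,b,s,r\rangle\cong(\ZZ/2)^2\times D_\infty$ preserves the geodesic containing $a\cap b$, and $\tau=rs$ is a translation along it. The \emph{column} $P=E\cdot\Delta$ is a convex right angled polyhedron, and $P/\langle\tau\rangle$ is a solid torus. The faces of $P$ form eight $E$-orbits, one for each of $c,d,e,c',d',e',x,y$. The stabiliser in $E$ of the face containing one of these is generated by its neighbours among $a,b,s,r$. Two faces of $P$ are adjacent exactly when they contain adjacent faces of one copy of $\Delta$. No face is adjacent or equal to its image under a non-zero power of $\tau$. Since all angles are right angles, two neighbours of a face $F$ are adjacent only if they meet $F$ in consecutive sides.

Let $R$ be the reflection group of $P$. Then $W=R\rtimes E$, so the groups
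\[
\G_N=R\rtimes\langle\tau^N\rangle,\qquad \G=\G_1,
\]
have finite index in $W$. Let $\chi\colon\G\to\ZZ$ be the homomorphism with $\chi(R)=0$ and $\chi(\tau)=1$. Call an element of $\G$ \emph{axial} if it is conjugate in $\G$ to a non-zero power of $\tau$.

The next result rests on Thurston's proof that $W$ virtually fibres (see~\cite{sullivan}). We go through it because we need to know the position of $\tau$.

\begin{prop}\label{fibres}
There is a torsion free, orientation preserving subgroup $\G'$ of finite index in $\G$ such that $\HH^3/\G'$ has two fibrations over the circle, whose fibre subgroups $K_0,K_1$ have the following properties: $K_0$ contains every axial element of $\G'$, and $K_1$ contains none.
\end{prop}

\begin{proof}
Take the cube $[0,1]^3$, and bisect each of the two faces normal to the $i$th axis by the plane $z_{i+1}=1/2$, indices being taken modulo $3$. The result is combinatorially a dodecahedron. The half faces $\{z_3=0,\,z_1\le 1/2\}$ and $\{z_1=1,\,z_2\le1/2\}$ are disjoint and have a common neighbour. The symmetries of $\Delta$ are transitive on such pairs, so we can identify $\Delta$ with the cube in such a way that these half faces are $s$ and $r$.

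Adjacent half faces lie in equal or perpendicular planes. Hence there is a homomorphism $\pi$ from $W$ to the reflection group of the cube, and the identification extends to a $\pi$-equivariant map $\HH^3\to\RR^3$. Away from the translates of the six bisecting segments this is a local homeomorphism. Along them, including at their endpoints, it is a double cover branched over a line parallel to a coordinate axis. Give $\HH^3$ the $W$-invariant smooth structure in which the map has the local form $(\zeta,u)\mapsto(\zeta^2,u)$, $(\zeta,u)\in\mathbb C\times\RR$, along the branch lines. The form $dz_1+dz_2+dz_3$ is non-zero on each coordinate direction, so its pull back $\alpha$ vanishes nowhere.

By Selberg's lemma we can choose $\G'$ torsion free, orientation preserving and of finite index, with $\pi(\G')$ consisting of translations. Then $\alpha$ descends to a non-singular closed form with integer periods on the closed manifold $\HH^3/\G'$. Let $\phi\colon\G'\to\ZZ$ be its class. By~\cite{tischler}, $K_0=\ker\phi$ is a fibre subgroup. Since $\pi(\tau)$ has order two, an axial element of $\G'$ is sent by $\pi$ to a translation of finite order, that is, to the identity. So it lies in $K_0$.

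For a large integer $m$, the rational class $\phi+\chi/m$ is also represented by a non-singular closed form, so its kernel $K_1$ is a fibre subgroup. On axial elements $\phi$ vanishes and $\chi$ does not. Thus none of them lies in $K_1$.
\end{proof}

\section{Steering a cusp}\label{sec:rods}

In this section we construct representations of the groups $\G_N$ from configurations of balls in $\RR^3$.

\begin{definition}
A \emph{rod} is a family of closed round balls $B_F\subset\RR^3$, indexed by the faces $F$ of $P$, such that the balls of adjacent faces have orthogonal boundaries. It is \emph{embedded} if the balls of distinct non-adjacent faces are disjoint.
\end{definition}

We call two balls adjacent if their faces are.

\subsection{The straight rod}
Let $a,b,s,r$ act on $\RR^3$ as the reflections in the planes $z_1=0$, $z_2=0$, $z_3=0$, $z_3=2t$ respectively. Then $\tau$ acts as the translation by $(0,0,\ell)$, which we also denote $\tau$. To the other faces of $\Delta$ assign the following balls:
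\begin{equation}\label{balls}
\begin{array}{c|c|c}
\text{face}&\text{centre}&\text{radius squared}\\ \hline
c,\ d&(0,12,0),\ (12,0,0)&54\\
e&(6,6,0)&18\\
x,\ y&(4,7,t),\ (7,4,t)&9\\
c',\ d'&(0,10,2t),\ (10,0,2t)&38\\
e'&(8,8,2t)&30
\end{array}
\end{equation}
Each ball has the same stabiliser in $E$ as the corresponding face of $P$. So the $E$-images of these balls are indexed equivariantly by the faces of $P$. By Lemma~\ref{table} they form an embedded rod, the \emph{straight rod}. Its balls miss the $z_3$-axis and lie within distance $20$ of it.

The eight balls centred at height $-2t$ form a closed chain about the axis, which we call the \emph{ring} $\Ring$. The \emph{segment} $\Seg$ consists of all balls centred at heights in $[-2t,2t]$. It is made up of $\Ring$, $\tau\Ring$ and $24$ \emph{inner} balls, and it lies in the interior of $\Ball(21)$. The key fact is that the two ends of a segment can be moved independently.

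\begin{theorem}\label{flex}
There are a neighbourhood $U$ of $\tau$ in the group of similarities of $\RR^3$ and a continuous deformation $\Seg(g)$, $g\in U$, of $\Seg=\Seg(\tau)$, in which adjacent balls remain orthogonal, the lower ring is $\Ring$, and the upper ring is $g\Ring$.
\end{theorem}

\begin{proof}
Give a ball $B$ with centre $z_B$ and radius $\varrho_B$ the coordinates $(z_B,\kappa_B)$, where $\kappa_B=|z_B|^2-\varrho_B^2$. Two balls are orthogonal exactly when
\[
f_{BB'}=2z_B\cdot z_{B'}-\kappa_B-\kappa_{B'}=0.
\]
These equations hold automatically within $\Ring$ and within $g\Ring$. There remains one equation for each adjacent pair containing an inner ball. By the implicit function theorem, it is enough to show that at $\Seg$ the gradients of these $f_{BB'}$, taken with respect to the coordinates of the inner balls, are linearly independent.

Suppose that $\sum\omega_{BB'}\nabla f_{BB'}=0$. (In the language of frameworks, $\omega$ is a stress.) Then for each inner ball $B$ we have
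\begin{equation}\label{stress}
\sum_{B'}\omega_{BB'}=0,\qquad\sum_{B'}\omega_{BB'}\,z_{B'}=0,
\end{equation}
the sums being over the neighbours of $B$. Equivalently, $\sum\omega_{BB'}L(z_{B'})=0$ for every affine function $L$.

First take $B=x$. Its neighbours $c,e,c',e',y$ have centres
\[
(0,12,0),\quad(6,6,0),\quad(0,10,2t),\quad(8,8,2t),\quad(7,4,t).
\]
These are not coplanar, so the solutions of~\eqref{stress} form a line. By inspection they are
\[
(\omega_{xc},\omega_{xe},\omega_{xc'},\omega_{xe'},\omega_{xy})=\mu\,(-4,7,3,0,-6),\qquad\mu\in\RR.
\]
Exchanging $z_1$ and $z_2$ gives the corresponding formula at $y$. The multiplier $\mu$ is the same, because $\omega_{xy}$ occurs in both. Similarly the mirror images $sx,sy$ at height $-t$ have a common multiplier $\bar\mu$.

Next take $B=e$, whose neighbours are $c,d,x,y,sx,sy$. The function $L=z_3$ gives $14t(\mu-\bar\mu)=0$. The function $L=12-z_1-z_2$ vanishes at the centres of $c,d$ and equals $1$ at the other four, so $14(\mu+\bar\mu)=0$. Hence $\mu=\bar\mu=0$. Only $\omega_{ec}$ and $\omega_{ed}$ now remain in~\eqref{stress} at $e$, and they vanish because $c,d$ have distinct centres. The same argument applies to the images of $e$ under $\langle a,b\rangle$.

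The only coefficients left are those joining an image of $c$ or $d$ at height $0$ to its two neighbours at heights $\pm2t$. These neighbours have distinct centres, so~\eqref{stress} makes these coefficients vanish too.
\end{proof}

Shrink $U$ so that $\Seg(g)\subset\Ball(21)$ for all $g\in U$. Let $(\Theta_k)_{k\in\ZZ}$ be similarities with $g_k=\Theta_k^{-1}\Theta_{k+1}\in U$ for all $k$. The upper ring of $\Theta_k\Seg(g_k)$ is $\Theta_{k+1}\Ring$, which is the lower ring of $\Theta_{k+1}\Seg(g_{k+1})$. We may therefore replace each segment $\tau^k\Seg$ of the straight rod by $\Theta_k\Seg(g_k)$. The result is the \emph{rod steered by} $(\Theta_k)$. Its $k$th segment lies in $\Theta_k\Ball(21)$. If $\Theta_{k+N}=\sigma\Theta_k$ for all $k$, then $\sigma B_F=B_{\tau^NF}$ for every face $F$, and we say that the rod has \emph{period} $(N,\sigma)$.

\begin{lemma}\label{local}
Given $k_0$, there are $\epsilon_0>0$ and a neighbourhood $U_0\subset U$ of $\tau$ with the following property. Suppose that all $g_k$ lie in $U_0$. Then distinct non-adjacent balls in the $j$th and $k$th segments, $|j-k|\le k_0$, are disjoint, and the hyperplanes they span in $\HH^4$ are at distance at least $\epsilon_0$.
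\end{lemma}

\begin{proof}
Apply $\Theta_j^{-1}$. There are then finitely many pairs to consider. They depend continuously on finitely many of the $g_i$, and they are disjoint when all $g_i=\tau$.
\end{proof}

\subsection{The group of a rod}\label{sec:rodgroup}
Consider an embedded rod of period $(N,\sigma)$. Assume either that it is the straight rod, with period $(1,\tau)$, or that $\sigma$ is an orientation preserving similarity of ratio greater than one. Define
\[
\rho\colon\G_N\to\Isom(\HH^4)
\]
by sending $\tau^N$ to $\sigma$ and the reflection in $F$ to the inversion in $\partial B_F$. An element preserves the orientation of $\HH^3$ if and only if its image preserves that of $\HH^4$.

Let $\mathbb U$ be the closed upper half space $\HH^4\cup\RR^3$, with the finite fixed point of $\sigma$ removed if there is one. No ball contains this point, since each ball is disjoint from its $\sigma$-image. So the half balls over the $B_F$ form a locally finite family in $\mathbb U$. Remove their relative interiors from $\mathbb U$ to obtain $\overline\Pi$, and put
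\[
\Pi=\overline\Pi\cap\HH^4,\qquad D=\overline\Pi\cap\RR^3.
\]

The neighbours of $B_F$ cut out a closed chain of discs on $\partial B_F$, in which consecutive discs are orthogonal and the others are disjoint. Therefore:
\begin{enumerate}
\item[($*$)] $D\cap\partial B_F$ consists of two disjoint polygons, each of which has one side on each neighbouring sphere, in the same cyclic order as the sides of $F$.
\end{enumerate}
In particular $\Pi$ has non-empty interior, and it has one wall for each face of $P$.

\begin{prop}\label{discrete}
The representation $\rho$ is discrete and faithful, and $\rho(R)D$ is contained in its regular set $\Omega$. If $\sigma$ has ratio greater than one, then $\Omega=\rho(R)D$ and $\rho(\G_N)$ is convex cocompact.
\end{prop}

\begin{proof}
Apply Section~\ref{sec:poincare} to $P$ and to $\Pi$. It shows that $\rho$ is faithful on $R$ and that $\rho(R)$ acts simply transitively on the translates of $\Pi$. Since $\sigma$ preserves $\Pi$ and has infinite order, $\rho$ is faithful, and the stabiliser of $\Pi$ is $\langle\sigma\rangle$.

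A point of $\overline\Pi$ lies on the closures of at most three walls. These are mutually orthogonal, so the images of $\overline\Pi$ under the finite group they generate fill a neighbourhood of the point. Hence $\rho(R)D$ is open, and the translates of $\overline\Pi$ form a locally finite tiling of $\HH^4\cup\rho(R)D$. As $\langle\sigma\rangle$ acts properly on $\overline\Pi$, the whole group acts properly on this space. So it is discrete and $\rho(R)D\subset\Omega$.

If $\sigma$ has ratio greater than one, then $\mathbb U/\langle\sigma\rangle$ is compact. Hence so is the quotient of $\HH^4\cup\rho(R)D$. This quotient is dense in the Hausdorff space $(\HH^4\cup\Omega)/\rho(\G_N)$, so the two coincide.
\end{proof}

\begin{lemma}\label{thin}
Suppose that any two distinct non-adjacent walls of $\Pi$ are at distance at least $3\epsilon$. If $g\in\G_N$ and $\rho(g)$ moves some point of $\HH^4$ by less than $\epsilon$, then $g$ is axial or has finite order.
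\end{lemma}

\begin{proof}
After moving the point slightly and conjugating $g$, we may assume that it is an interior point $o$ of $\Pi$. Write $\rho(g)=w\sigma^j$ with $w\in\rho(R)$. The walls at distance less than $\epsilon$ from $o$ are mutually orthogonal, so their reflections generate a finite group. Some element $w_0$ of this group takes $\rho(g)o$ to the same side of all these walls as $o$, without increasing its distance from $o$. Then $w_0w\sigma^jo\in\Pi$. Since $\sigma^jo$ is interior to $\Pi$, it follows that $w_0w=1$, and so $d_\HH(o,\sigma^jo)<\epsilon$.

If $w=1$, then $g$ is a power of $\tau$. Otherwise some wall $H$ is at distance less than $\epsilon$ from $o$, and then $d_\HH(H,\sigma^jH)<3\epsilon$. So $H$ and $\sigma^jH$ are equal or adjacent, which forces $j=0$. Thus $\rho(g)=w_0^{-1}$ has finite order.
\end{proof}

\section{The criterion for wildness}\label{sec:criterion}

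This section is purely topological. The obstruction to tameness is that a cross-section of the end would have to map with degree one onto $3$-manifolds of arbitrarily large simplicial volume.

\begin{theorem}\label{criterion}
Let $Q$ be a closed orientable $3$-manifold which fibres over the circle with connected fibre $S$ of genus at least two. Let $J\subset Q$ be a solid torus whose core represents a non-trivial element of $\pi_1(S)$. Let $\overline M$ be a compact connected orientable $4$-manifold, let $\partial_+$ be a union of components of $\partial\overline M$, and let $f\colon\overline M\to Q$ induce an isomorphism of fundamental groups. Suppose that the restriction $p=f|_{\partial_+}$ is a homeomorphism over a neighbourhood of $\partial J$, and that $X=p^{-1}(J)$ is hyperbolic. Then the interior $M$ of the cover of $\overline M$ corresponding to $\pi_1(S)$ is not tame.
\end{theorem}

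\begin{proof}
Choose a collar $\partial_+\times[2/3,1]$ of $\partial_+=\partial_+\times\{1\}$. After a homotopy we may assume that $f(\xi,u)=p(\xi)$ on the collar. Extend the collar coordinate to a function $u\colon\overline M\to[0,1]$ which is less than $2/3$ off the collar and vanishes exactly on $\partial\overline M\setminus\partial_+$. Lift $(f,u)$ to the infinite cyclic covers and restrict to interiors. This gives a proper map
\[
\Phi\colon M\to S\times O,\qquad O=\RR\times(0,1).
\]
It is a homeomorphism over a non-empty open set, so it has degree $\pm1$.

The solid torus $J$ lifts to infinitely many disjoint copies $J_1,J_2,\ldots$ in $S\times\RR$. The preimage of $J_i$ in the lift of $\partial_+$ is a copy $X_i$ of $X$. Fix $m$, and choose $n$ so that $J_1,\ldots,J_m\subset S\times(-n,n)$. Regard these solid tori as lying in $S\times C$, where $C=\RR/(2n+1)\ZZ$. Let $Z_m$ be the closed manifold obtained from $S\times C$ by replacing $J_i$ with $X_i$ for $i\le m$, glued in by $p$. The map $Z_m\to S\times C$ which is $p$ on each $X_i$ and the identity elsewhere has degree one.

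We claim that the tori $\partial X_i$ are incompressible in $Z_m$. They are incompressible in $X_i$, since $X$ is hyperbolic. Suppose that $\partial J_i$ had a compressing disc in the complement of the solid tori. The core of $J_i$ has infinite order in $\pi_1(S\times C)$, so the boundary of the disc would be a meridian. Adding a meridian disc would give a sphere which meets the core transversely once. This is impossible, because $\pi_2(S\times C)=0$. The claim follows, and (F2) gives
\begin{equation}\label{volume}
\|Z_m\|\ge m\vol(X)/v_3.
\end{equation}

Let $I=[-n,n]\times[1/3,2/3]\subset O$. Define $\theta\colon O\setminus I\to C$ to be the first coordinate on the strip $[-n,n]\times(2/3,1)$, and extend it continuously so that the rest of $O\setminus I$ goes into the complementary arc $[n,n+1]$. It has degree $\pm1$ on a loop about $I$. The set $M'=\Phi^{-1}(S\times(O\setminus I))$ has compact complement in $M$, and we have a map
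\[
\Psi_0=(\mathrm{id}\times\theta)\circ\Phi\colon M'\to S\times C.
\]
For $i\le m$ we have $\Psi_0^{-1}(J_i)=X_i\times(2/3,1)$, and on this set $\Psi_0$ is the projection to $X_i$ followed by $p$. Hence $\Psi_0$ factors through a continuous map $\Psi\colon M'\to Z_m$.

Now suppose that $M$ is the interior of a compact manifold $Y$. Removing a thin enough collar of $\partial Y$ leaves a compact manifold $Y'$ whose interior contains $\Phi^{-1}(S\times I)$. Its boundary $\Sigma\subset M'$ is homeomorphic to $\partial Y$. As $\Phi$ has degree $\pm1$, it takes $[Y',\Sigma]$ to a generator of $H_4(S\times O,S\times(O\setminus I))$. It therefore takes $[\Sigma]$ to a generator of $H_3(S\times(O\setminus I))$. Thus $\Psi_0|_\Sigma$ has total degree $\pm1$, and so does $\Psi|_\Sigma$. By (F1) and~\eqref{volume},
\[
\|\partial Y\|\ge m\vol(X)/v_3.
\]
This holds for every $m$, whereas $\|\partial Y\|$ is finite. The contradiction proves the theorem.
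\end{proof}

\section{Knotted rods}\label{sec:knot}

In this section we steer a rod along a knot and verify the criterion for the resulting group.

Let $\delta(z)=2z$, and identify $(\RR^3\setminus\{0\})/\langle\delta\rangle$ with $S^2\times S^1$. By (F4) there is a smooth knot $\bar\gamma$ in this manifold which generates its fundamental group and has hyperbolic exterior. Fix a closed tubular neighbourhood $V$ of $\bar\gamma$. The knot lifts to a regular injective curve $\gamma\colon\RR\to\RR^3\setminus\{0\}$ with $\gamma(u+1)=2\gamma(u)$. A framing of $\bar\gamma$ gives a smooth path $A(u)$ of orientation preserving linear similarities with
\[
A(u)(0,0,1)=\gamma'(u),\qquad A(u+1)=2A(u).
\]
For a positive integer $N$, put
\[
\Theta_k(z)=\gamma(k/N)+\frac{1}{N\ell}A(k/N)z.
\]
Then $\Theta_{k+N}=\delta\Theta_k$. Writing $u=k/N$, we have
\[
\Theta_k^{-1}\Theta_{k+1}(z)=N\ell A(u)^{-1}\bigl(\gamma(u+1/N)-\gamma(u)\bigr)+A(u)^{-1}A(u+1/N)z.
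\]
So $\Theta_k^{-1}\Theta_{k+1}\to\tau$ as $N\to\infty$, uniformly in $k$. For large $N$ we thus obtain a steered rod of period $(N,\delta)$.

\begin{lemma}\label{embedded}
For large $N$ this rod is embedded, its balls project into the interior of $V\setminus\bar\gamma$, and the polygon through the centres of a ring projects to a meridian of $\bar\gamma$.
\end{lemma}

\begin{proof}
Let $c_0$ be as in Lemma~\ref{chord}. Fix $k_0>21/(c_0\ell)$ and take $N>k_0$. The $k$th segment lies within distance $21|\gamma'(k/N)|/(N\ell)$ of $\gamma(k/N)$. By Lemma~\ref{chord}, it is disjoint from the $j$th segment when $|j-k|\ge k_0$, and it misses $\gamma(v)$ when $|v-k/N|\ge k_0/N$. For large $N$, Lemma~\ref{local} deals with $|j-k|\le k_0$. So the rod is embedded.

The projected balls lie within distance $O(1/N)$ of $\bar\gamma$, hence in the interior of $V$ for large $N$. Finally, the arcs $v\mapsto\Theta_k^{-1}\gamma((k+v)/N)$, $|v|\le k_0$, converge in $C^1$ to $v\mapsto(0,0,\ell v)$, uniformly in $k$. The straight rod misses the $z_3$-axis, and $\Ring$ encircles it once. The remaining assertions follow.
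\end{proof}

Fix such an $N$, and let $\rho$ and $D$ be as in Section~\ref{sec:rodgroup}. Write $\bar D=D/\langle\delta\rangle$, and let $\bar P$ be the solid torus $P/\langle\tau^N\rangle$.

By ($*$), we can define a map $h\colon\partial D\to\partial P$ cell by cell, so that it takes each of the two polygons on $\partial B_F$ homeomorphically onto $F$ and satisfies $h\delta=\tau^Nh$. On both surfaces two polygons meet along each edge and three meet at each vertex. So $h$ is a double covering. It descends to a double covering $\bar h\colon\partial\bar D\to\partial\bar P$.

\begin{lemma}\label{exterior}
One component $X_0$ of $\bar D$ is homeomorphic to the exterior of $\bar\gamma$, and $\bar h$ maps $\partial X_0$ homeomorphically onto $\partial\bar P$.
\end{lemma}

\begin{proof}
The balls of the faces containing a given cell of $\partial P$ have non-empty convex intersection. Choose a point in each such intersection, equivariantly, and extend linearly over the barycentric subdivision. This gives an equivariant map $\iota\colon\partial P\to\bigcup B_F$ with $\iota(F)\subset B_F$. It descends to $\bar\iota\colon\partial\bar P\to V\setminus\bar\gamma$.

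A meridian of $\bar P$ runs once through the faces of a ring, so by Lemma~\ref{embedded} it goes to a meridian of $\bar\gamma$. By equivariance, a longitude goes to a curve which winds once round $V$. Hence $\bar\iota$ is an isomorphism on $\pi_1$.

On each polygon in $\partial B_F$, both $\iota h$ and the inclusion take values in the convex set $B_F$. The straight line homotopy therefore shows that the inclusion $\partial\bar D\to V\setminus\bar\gamma$ is homotopic to $\bar\iota\bar h$. So each component of $\partial\bar D$ is a $\pi_1$-injective torus in $V\setminus\bar\gamma\cong T^2\times(0,1]$. By (F3) it is parallel to $\partial V$. It is therefore $\pi_1$-surjective, so it covers $\partial\bar P$ with degree one.

The component nearest to $\partial V$ bounds a region $X_0$ which contains the complement of $V$ and is homeomorphic to the exterior of $\bar\gamma$. The interior of $X_0$ meets $\bar D$ and misses $\partial\bar D$. Hence $X_0$ is a component of $\bar D$.
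\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wild}]
With $\G'$ and $K_0$ as in Proposition~\ref{fibres}, put $G=\G'\cap\G_N$ and $K=K_0\cap G$. Then $Q=\HH^3/G$ fibres over the circle with fibre subgroup $K=\pi_1(S)$, and $K$ contains every axial element of $G$. By Proposition~\ref{discrete},
\[
\overline M=(\HH^4\cup\Omega)/\rho(G)
\]
is a compact orientable manifold. In particular the injectivity radius of $M=\HH^4/\rho(K)$ is bounded away from zero. We check the hypotheses of Theorem~\ref{criterion}.

Extend $\bar h|_{\partial X_0}$ to a homeomorphism from a collar of $\partial X_0$ onto a collar of $\partial\bar P$. Let $J_0$ be the solid torus which is the closure of the rest of $\bar P$. As $h$ is equivariant, the map $\pi_1(\partial X_0)\to\pi_1(\bar P)=\ZZ$ is the restriction of the map $\pi_1(X_0)\to\pi_1(S^2\times S^1)=\ZZ$. Since $J_0$ is aspherical, we can extend further to a map $X_0\to\bar P$ which induces the latter homomorphism and sends the complement of the collar into $J_0$. Let $J_1$ be a slightly larger concentric solid torus in the interior of $\bar P$. Its preimage is a copy of $X_0$.

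Let $D_+\subset D$ be the preimage of $X_0$. Our map lifts to an equivariant map $D_+\to P$ which agrees with $h$ on the boundary. It takes points of $\partial B_F$ into $F$, so it extends by reflection to a $\G_N$-equivariant map
\[
\tilde p\colon\rho(R)D_+\to\HH^3.
\]
This is a homeomorphism over the complement of the translates of the lift of $J_0$. Its domain is open and closed in $\Omega$, so $\partial_+=\rho(R)D_+/\rho(G)$ is a union of components of $\partial\overline M$. The group $G$ acts freely on $\HH^4\cup\Omega$, and $\HH^3$ is contractible. Hence $\tilde p$ extends to a $G$-equivariant map on $\HH^4\cup\Omega$. This descends to a map $f\colon\overline M\to Q$ which is an isomorphism on $\pi_1$.

The lift $\tilde J_1\subset P$ of $J_1$ has stabiliser $\langle\tau^N\rangle$ in $\G_N$ and is disjoint from its other translates. Its image in $Q$ is therefore a solid torus $J$ whose core generates $G\cap\langle\tau^N\rangle$. This generator is axial, so it is a non-trivial element of $K$. The map $p=f|_{\partial_+}$ is a homeomorphism over a neighbourhood of $\partial J$. Moreover $p^{-1}(J)$ is a finite cyclic cover of $X_0$, so it is hyperbolic. By Theorem~\ref{criterion}, $M$ is not tame.
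\end{proof}

\section{Algebraic limits}\label{sec:limits}

In this section we prove Theorem~\ref{thm:limit}. The group must now stay fixed, so we take $N=1$ and steer by the powers of a single similarity.

Identify $\RR^3$ with $\mathbb C\times\RR$ by the coordinates $(\zeta,z_2)$, where $\zeta=z_3+iz_1$. Then $\tau(\zeta,z_2)=(\zeta+\ell,z_2)$. Following J{\o}rgensen's cyclic example, put
\begin{equation}\label{spiral}
\lambda_n=\exp\Bigl(\frac{2\pi i}{n}+\frac{20\pi}{n^2}\Bigr),\qquad
\sigma_n(\zeta,z_2)=(\lambda_n\zeta+\ell,\ |\lambda_n|z_2).
\end{equation}
Clearly $\sigma_n\to\tau$. Also $\lambda_n^n\to1$ and $(\lambda_n^n-1)/(\lambda_n-1)\to-10i$. Hence
\[
\sigma_n^n\to q,\qquad\text{where } q(\zeta,z_2)=(\zeta-10i\ell,z_2).
\]
Thus $q$ translates by $10\ell$ in a direction perpendicular to the straight rod.

For large $n$, consider the rod steered by $\Theta_k=\sigma_n^k$. It has period $(1,\sigma_n)$. For $n=\infty$ we take $\sigma_\infty=\tau$, which gives the straight rod.

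\begin{lemma}\label{uniform}
There is $\epsilon>0$ such that, for all large $n$ and for $n=\infty$, this rod is embedded and its distinct non-adjacent walls are at distance at least $3\epsilon$.
\end{lemma}

\begin{proof}
For balls in segments whose indices differ by at most $4$, apply Lemma~\ref{local}. In the remaining case we may assume by periodicity that the balls lie in $\Ball(21)$ and $\sigma_n^k\Ball(21)$, with $k\ge5$. By Lemma~\ref{spiralest} the second lies outside $\Ball(22)$. So the two walls are at distance at least $\log(22/21)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
By Lemma~\ref{uniform} and Proposition~\ref{discrete}, these rods give discrete faithful representations $\rho_n$ of $\G$, for large $n$ and for $n=\infty$. The group $\G$ is generated by $\tau$ and the reflections in the faces of one segment. Since $\sigma_n\to\tau$ and $\Seg(\sigma_n)\to\Seg$, we have $\rho_n\to\rho_\infty$ algebraically.

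Restrict these representations to the closed surface group $K_1$ of Proposition~\ref{fibres}. This gives (2). The group $K_1$ is torsion free and has no axial elements. By Lemma~\ref{thin}, every non-trivial element of $\rho_n(K_1)$, $n\le\infty$, moves every point by at least $\epsilon$. This gives (1).

Choose $n_0\ge1$ with $\tau^{n_0}\in\G'$. We keep only those large $n$ which are multiples of $n_0$, and renumber at the end. Then $\tau^n$ normalises $K_1$. Fix a non-trivial $g\in K_1$. The elements $\tau^ng\tau^{-n}$ lie in $K_1$, and
\[
\rho_n(\tau^ng\tau^{-n})=\sigma_n^n\,\rho_n(g)\,\sigma_n^{-n}\longrightarrow q\rho_\infty(g)q^{-1}.
\]

By Proposition~\ref{discrete}, the limit set $\Lambda_\infty$ of $\rho_\infty(K_1)$ is contained in the union of $\infty$ and the balls of the straight rod. So its finite points lie within distance $20$ of the $z_3$-axis. By (1), $\rho_\infty(g)$ is loxodromic, so it has a finite fixed point $\xi\in\Lambda_\infty$. Since $10\ell>40$, the point $q\xi$ is not in $\Lambda_\infty$. It is fixed by the loxodromic $q\rho_\infty(g)q^{-1}$, which therefore does not belong to $\rho_\infty(K_1)$. Hence no subsequence converges strongly. Moreover $q\xi$ is a limit of fixed points of the loxodromics $\rho_n(\tau^ng\tau^{-n})$, so the limit sets of $\rho_n(K_1)$ do not converge to $\Lambda_\infty$. This gives (3).
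\end{proof}

\section*{Appendix: Euclidean Estimates}

\begin{applemma}\label{table}
The $E$-images of the balls~\eqref{balls} form an embedded rod.
\end{applemma}

\begin{proof}
The configuration is invariant under the exchange of $z_1$ and $z_2$. Up to symmetry there are thus five types of ball, whose centres are as follows.
\[
\begin{array}{c|c|c}
\text{type}&(z_1,z_2)&z_3/t\\ \hline
c&(0,\pm12),\ (\pm12,0)&0\bmod4\\
e&(\pm6,\pm6)&0\bmod4\\
c'&(0,\pm10),\ (\pm10,0)&2\bmod4\\
e'&(\pm8,\pm8)&2\bmod4\\
x&(\pm4,\pm7),\ (\pm7,\pm4)&\text{odd}
\end{array}
\]
By~\eqref{adj}, every adjacent pair is equivalent to one of
\[
ce,\quad cc',\quad cx,\quad ex,\quad c'e',\quad c'x,\quad e'x,\quad xy.
\]
Using $t^2=22$, the squared distances between the centres are respectively
\[
72,\quad92,\quad63,\quad27,\quad68,\quad47,\quad39,\quad18.
\]
Each is the sum of the two squared radii, so adjacent balls are orthogonal.

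In each entry of the next table, the first number is the least squared distance between the centres of distinct non-adjacent balls of the given types. The second is the square of the sum of their radii, rounded up.
\[
\begin{array}{c|ccccc}
&c&e&c'&e'&x\\ \hline
c&288,\,216&360,\,135&332,\,183&168,\,165&135,\,108\\
e&&144,\,72&140,\,109&96,\,95&123,\,53\\
c'&&&200,\,152&388,\,136&107,\,84\\
e'&&&&256,\,120&167,\,72\\
x&&&&&64,\,36
\end{array}
\]
The first number always exceeds the second, so non-adjacent balls are disjoint.
\end{proof}

The last two lemmas keep distant segments of a steered rod apart.

\begin{applemma}\label{chord}
Let $\gamma\colon\RR\to\RR^3\setminus\{0\}$ be smooth, regular and injective, with $\gamma(u+1)=2\gamma(u)$. There is $c_0>0$ such that for all $u,v$,
\[
|\gamma(u)-\gamma(v)|\ge c_0\min\{|u-v|,1\}\,\bigl(|\gamma'(u)|+|\gamma'(v)|\bigr).
\]
\end{applemma}

\begin{proof}
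By symmetry and scaling we may take $0\le u\le1$ and $v>u$. For small $v-u$ the estimate follows from regularity. For large $v-u$ it holds because $|\gamma(v)|$ and $|\gamma'(v)|$ are both comparable to $2^v$. In the remaining range it follows from injectivity and compactness.
\end{proof}

\begin{applemma}\label{spiralest}
Let $\sigma_n$ be as in~\eqref{spiral}, and let $\sigma_\infty=\tau$. For all large $n$ and for $n=\infty$, the balls $\Ball(22)$ and $\sigma_n^k\Ball(22)$ are disjoint for every $k\ge5$.
\end{applemma}

\begin{proof}
For $n=\infty$ this holds because $5\ell>44$. Otherwise write $\lambda=\lambda_n$. The second ball has radius $22|\lambda|^k$, and its centre is at distance $\ell|\lambda^k-1|/|\lambda-1|$ from the origin. Now $n|\lambda-1|\to2\pi$ and $44\pi/\ell<8$. So for large $n$ it is enough to show that
\[
\beta_k=\frac{|\lambda^k-1|}{|\lambda|^k+1}\ge\frac8n.
\]
For $\varrho>0$ we have
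\[
|\varrho e^{i\vartheta}-1|^2=(\varrho-1)^2+4\varrho\sin^2(\vartheta/2)\ge(\varrho+1)^2\sin^2(\vartheta/2).
\]
Hence if $5\le k\le n/2$, then $\beta_k\ge\sin(\pi k/n)\ge2k/n\ge10/n$. If $k\ge n/2$, then
\[
\beta_k\ge\frac{|\lambda|^k-1}{|\lambda|^k+1}=\tanh\frac{10\pi k}{n^2}\ge\tanh\frac{5\pi}{n},
\]
which exceeds $8/n$ for large $n$.
\end{proof}

\end{document}
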